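\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Hypothesis}{Hypothesis}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[A resolvent criterion for null controllability]
{Null controllability with finitely many inputs: a necessary and sufficient resolvent criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}
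\maketitle

\noindent{\bf Abstract:}
We characterize the null controllability of $\dot y=Ay+Bu$ when $A$ generates an arbitrary $C_0$-semigroup on a Hilbert space and there are finitely many inputs, which may act at points or on the boundary. The system is null controllable if and only if it satisfies the Hautus test with an exponential weight and $A$ is of \emph{finite type}. The second condition says that finitely many singular values of the resolvent compensate the Blaschke product of the eigenvalues, up to an exponential factor. No analyticity, normality, basis property or gap condition is assumed. The same data determine the minimal control time up to a factor depending only on the number of inputs. The generators of finite type are exactly those which can be null controlled with finitely many inputs, and for them the Hautus test decides null controllability for control operators of infinite rank as well. We apply the results to null controllability with vanishing energy, parabolic systems with measurable coefficients, networks and delay systems.

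\section{Introduction and preliminaries}

Pandolfi, Priola and Zabczyk \cite{PPZ}, following \cite{PZ}, studied when every state of a linear system with boundary or point controls can be brought to rest with arbitrarily small energy. This property is called null controllability with vanishing energy (NCVE). Their answer is a condition on the spectrum, but it presupposes null controllability, which in their view has to be checked separately for each concrete equation. In finite dimensions there is no such difficulty, because the Hautus test \cite{Ha} decides the matter.

Here we give a resolvent criterion for null controllability which is necessary and sufficient for all the systems of \cite{PPZ} with finitely many inputs. It is stated in Corollary~\ref{crit}, which combines Theorems~\ref{nec} and~\ref{suf}. Theorem~\ref{exi} completes the description of the generators for which finitely many inputs can suffice. The proofs are in Section~2 and the applications in Section~3. The classical facts that we use are collected in the Appendix.

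Throughout, $H$ and $U$ are separable complex Hilbert spaces and $A$ generates a $C_0$-semigroup on $H$ with growth bound $\omega_0$. We fix a real number $\omega>\omega_0$. The extension of $A$ to $(\dom A^*)'$, with domain $H$, is denoted by $\A$. We consider the system
\begin{equation}\label{sys}
\dot y=\A y+Bu,\qquad y(0)=y_0\in H,
\end{equation}
whose solution is the continuous $(\dom A^*)'$-valued function
\[
y(t)=e^{At}y_0+(Lu)(t),\qquad (Lu)(t)=\int_0^te^{\A(t-s)}Bu(s)\,ds .
\]
By a \emph{control operator} we always mean one which satisfies the standing assumption of \cite{PPZ}.

\begin{Hypothesis}\label{hyp}
$B\in\mathcal L(U,(\dom A^*)')$, and $L$ is bounded from $L^2(0,T;U)$ to $L^2(0,T;H)$ for each $T>0$.
\end{Hypothesis}

This includes all bounded and all admissible control operators. We write
\[
\la=\xi+i\eta,\qquad \xi_\pm=\max(\pm\xi,0),
\]
and, for $\la\in\rho(A)$,
\[
R(\la)=(\la-A)^{-1},\qquad G(\la)=(\la-\A)^{-1}B\in\mathcal L(U,H).
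\]
The letters $c,C$ denote positive constants which may change from line to line.

\begin{Definition}
System \eqref{sys} is \emph{null controllable in time $T$} if for each $y_0\in H$ there is $u\in L^2(0,T;U)$ with $y(T)=0$. The infimum of these times is $T_*\in[0,\infty]$, and the system is \emph{null controllable} if $T_*<\infty$. It is \emph{NCVE} if each $y_0$ can be steered to $0$ in finite time by controls of arbitrarily small $L^2$ norm.
\end{Definition}

\begin{Definition}
Let $\tau\in[0,\infty]$ be the infimum of the numbers $t\ge0$ for which there is $C$ such that
\begin{equation}\label{hautus}
|p|\le Ce^{t|\xi|}\big(|(\bar\la-A^*)p|+|B^*p|\big),\qquad \la\in\C,\quad p\in\dom A^* .
\end{equation}
We say that the \emph{exponential Hautus test} holds if $\tau<\infty$.
\end{Definition}

\subsection{Generators of finite type}

We say that $A$ has \emph{discrete spectrum} if each point of $\sigma(A)$ is isolated and has a Riesz projection of finite rank. We then list the eigenvalues $\la_j$ with their algebraic multiplicities. The list may be finite or empty. For $\xi,r>\omega_0$ put
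\[
\Pi(\la)=\sum_j\re\frac2{\la-\la_j},\qquad d(r)=\sup_{\xi=r}\Pi(\la),\qquad d(A)=\lim_{r\to\infty}d(r).
\]
The function $d(r)$ is nonincreasing, by the Poisson formula. It is finite for all $r$ if it is finite for one, since the terms of the sums are comparable. The number $d(A)$ is a uniform upper density of the spectrum. It equals $2\pi$ for $\la_j=ij$, $j\in\Z$, and $0$ for $\la_j=-j^2$.

If $d(A)<\infty$, the eigenvalues are the zeros of a Blaschke product $b_r$ in the half plane $\xi<r$, with
\[
|b_r(\la)|=\prod_j\Big|\frac{\la-\la_j}{2r-\bar\la-\la_j}\Big| .
\]
We put $b=b_\omega$. Finally, for a bounded operator $S$ between Hilbert spaces, let $a_j(S)=\inf\{\|S-F\|:\operatorname{rank}F<j\}$ be its singular values, and let
\[
\Lambda_k(S)=\prod_{j=1}^k\big(1+a_j(S)\big).
\]

\begin{Definition}\label{type}
Let $k\ge1$ be an integer. The generator $A$ is \emph{of type $k$} if it has discrete spectrum, $d(A)<\infty$, and there are $\theta,C\ge0$ such that
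\begin{equation}\label{ft}
\Big|\log\Big(|b(\la)|\,\Lambda_k(R(\la))\Big)\Big|\le\theta|\xi|+C,\qquad \xi<\omega,\quad\la\in\rho(A).
\end{equation}
The infimum of these $\theta$ is denoted by $\theta_k(A)$. We say that $A$ is \emph{of finite type} if it is of type $k$ for some $k$.
\end{Definition}

We shall see that the choice of $\omega$ is irrelevant. For a $k\times k$ matrix the left side of \eqref{ft} is bounded, because the product of the singular values is the modulus of the determinant. In general, \eqref{ft} asks that a fixed number of singular values account for the whole determinant, up to an exponential factor. Section~3 shows that this holds for parabolic systems, strings, beams and Schr\"odinger equations on an interval, for delay equations, and for their interconnections.

\subsection{Main results and discussion}

Our first theorem is the necessary condition.

\begin{Theorem}\label{nec}
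Let $1\le m=\dim U<\infty$. If system \eqref{sys} is null controllable, then $A$ is of type $m$, and
\[
d(A)\le mT_*,\qquad \theta_m(A)\le3mT_* .
\]
\end{Theorem}

In the sufficient condition the dimension of $U$ is arbitrary.

\begin{Theorem}\label{suf}
Let $A$ be of type $k$ and let $B$ be any control operator. Then system \eqref{sys} is null controllable if and only if the exponential Hautus test holds. Moreover,
\[
\tau\le T_*\le 2d(A)+5\theta_k(A)+2k\tau .
\]
\end{Theorem}

\begin{Theorem}\label{exi}
If $A$ is of type $k$, there is a control operator with $U=\C^{k+1}$ for which \eqref{sys} is null controllable.
\end{Theorem}

By Theorems~\ref{nec} and~\ref{exi}, \emph{a generator can be null controlled with finitely many inputs if and only if it is of finite type.} Theorems~\ref{nec} and~\ref{suf} give at once the announced criterion.

\begin{Corollary}\label{crit}
Let $1\le m=\dim U<\infty$. System \eqref{sys} is null controllable if and only if $A$ is of finite type and the exponential Hautus test holds. In this case $A$ is of type $m$ and
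\[
\frac{\Theta}{19m}\le T_*\le\Theta,\qquad\text{where}\quad \Theta=2d(A)+5\theta_m(A)+2m\tau .
\]
In particular, the system is null controllable in every positive time if and only if $A$ is of type $m$ and $d(A)=\theta_m(A)=\tau=0$.
\end{Corollary}

We can now remove the controllability assumption from the characterization of NCVE. Let $s(A)=\sup\{\re\la:\la\in\sigma(A)\}$.

\begin{Corollary}\label{ncve}
Let $e^{At}$ be eventually compact.
\begin{itemize}
\item[(i)] If $A$ is of finite type, then \eqref{sys} is NCVE if and only if $s(A)\le0$ and $\tau<\infty$.
\item[(ii)] If $A$ is not of finite type and $\dim U<\infty$, then \eqref{sys} is not NCVE.
\end{itemize}
\end{Corollary}

\begin{proof}
For such semigroups, NCVE is equivalent to null controllability together with $s(A)\le0$, by \cite[Corollary~1.8 and Lemma~1.9]{PPZ}. Apply Theorems~\ref{nec} and~\ref{suf}.
\end{proof}

Infinite-dimensional Hautus tests go back to Fattorini \cite{Fa} and, in quantitative form, to Russell and Weiss \cite{RW}. Duyckaerts and Miller \cite{DM} showed that conditions like \eqref{hautus} are necessary for null controllability, so the inequality $\tau\le T_*$ is essentially known. They also gave sufficient resolvent conditions for analytic normal semigroups. In \cite{ABGM} the exponential test is shown to detect the minimal time, or its finiteness, for several classes of parabolic problems.

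The other general criteria known to us require spectral structure or prior information on controllability. The moment method \cite{FR,AI,ABGT} and the interpolation criteria of \cite{JPP} work with bases or complete families of eigenvectors. The block moment method \cite{BBM,BM} treats parabolic spectra under a weak gap condition. Olive \cite{Ol} reduces null controllability to the qualitative Hautus test for systems which are already null controllable up to finite-dimensional spaces. Corollary~\ref{crit} has no assumption of these kinds. On the other hand, \cite{ABGT,BBM,BM} compute $T_*$ exactly in their settings, whereas our constants are not claimed to be optimal. We also make no claim when $\dim U=\infty$ and $A$ is not of finite type.

The use of B\'ezout identities and corona theorems in controllability is due to Fuhrmann \cite{Fu} and Yamamoto \cite{Ya}; see also \cite{FC}. The first two steps in the proof of Theorem~\ref{nec} follow an idea used for stabilizability in \cite{RZ,JZ}. Definition~\ref{type} was suggested by the work of Treil and Wick \cite{TW} on the operator corona problem in finite codimension, where the pointwise lower bound must also be supplemented by a global condition. To prove Theorem~\ref{suf}, we choose feedbacks of rank at most $k$ whose closed loop characteristic functions are nowhere simultaneously small. We then combine the closed loop resolvents by means of Skoda's division theorem \cite{Sk}.

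\begin{Remark}
Finite type does not follow from the exponential Hautus test, even for one input and a selfadjoint $A$ with $\sum1/|\la_j|<\infty$. Let $A$ be diagonal in $\ell^2$ with eigenvalues $-n^3-je^{-n^3}$, $1\le j\le n$, $n\ge1$, and let $B\in\ell^2$ have the corresponding entries $e^{-n^3}$.

If the eigenvalue nearest to $\la$ lies in the $n$th group and is at distance less than $1$, the others are at distance at least $e^{-n^3}/2$. So $(\bar\la-A^*)p$ controls all coordinates of $p$ but one, and $B^*p$ controls the last. This gives $\tau\le2$. However, at $\la=-n^3$ we have, with $\omega=0$,
\[
|b|\,\Lambda_k(R)\le(ne^{-n^3})^n(2e^{n^3})^k .
\]
Hence $A$ is not of finite type, and no finite number of inputs makes it null controllable.
\end{Remark}

\section{Proofs of the main results}

We begin with a normalization and three lemmas. Let $A$ have discrete spectrum satisfying the Blaschke condition. Differentiating the logarithm of each factor of $|b_r|$ with respect to $r$ gives
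\begin{equation}\label{bl1}
-\log|b_r(\la)|=\int_\xi^r\Pi(2s-\bar\la)\,ds,\qquad \omega_0<\xi\le r,
\end{equation}
and, for $\omega_0<r\le r'$ and $\xi\le r$,
\begin{equation}\label{bl2}
0\le\log\Big|\frac{b_r(\la)}{b_{r'}(\la)}\Big|=\int_r^{r'}\Pi(2s-\bar\la)\,ds\le(r'-r)\,d(r).
\end{equation}
If $d(A)<\infty$, then $R$ and $1/b_{r'}$ are bounded on the strip $r\le\xi\le r'$, the latter by \eqref{bl1}. Together with \eqref{bl2}, this shows that Definition~\ref{type} and the number $\theta_k(A)$ do not depend on $\omega$.

Replacing $A$ by $A-\omega$ affects neither Hypothesis~\ref{hyp} nor the numbers $T_*$, $\tau$, $d(A)$, $\theta_k(A)$. \emph{In this section we therefore assume that $\omega=0$ and $\omega_0<-4$.} For $\xi<0$ we have
\begin{equation}\label{bl3}
-\log|b(\la)|=\sum_j\log\frac{|\bar\la+\la_j|}{|\la-\la_j|},\qquad
0\le\log\frac{|\bar\la+\la_j|}{|\la-\la_j|}\le\frac{2|\xi|\,|\re\la_j|}{|\la-\la_j|^2}.
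\end{equation}

\begin{Lemma}\label{lemG}
An operator $B\in\mathcal L(U,(\dom A^*)')$ satisfies Hypothesis~\ref{hyp} if and only if $G$ is bounded on $\xi\ge0$. In this case, for $\la\in\rho(A)$ and $n\ge1$,
\begin{equation}\label{GR}
G(\la)=(I-\xi R(\la))\,G(i\eta),\qquad \Lambda_n(G(\la))\le C_n(1+|\xi|)^n\Lambda_n(R(\la)).
\end{equation}
\end{Lemma}

\begin{proof}
The equality in \eqref{GR} is the resolvent identity. For $u(t)=e^{i\eta t}v$ we have $(Lu)(t)=(e^{i\eta t}-e^{At})G(i\eta)v$. Integrating over an interval on which $\|e^{At}\|\le1/2$, we see that Hypothesis~\ref{hyp} bounds $G$ on the imaginary axis. Since $\xi R(\la)$ is bounded on $\xi\ge0$, so is $G$. The inequality in \eqref{GR} follows from \eqref{A1}. Conversely, the Laplace transform of $Lu$ is $G\hat u$, so boundedness of $G$ implies Hypothesis~\ref{hyp} by the Paley--Wiener theorem.
\end{proof}

\begin{Lemma}\label{pole}
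Let $\la_0$ be an isolated eigenvalue of finite algebraic multiplicity $n_0$. Near $\la_0$,
\[
\Lambda_n(R(\la))\le C_n|\la-\la_0|^{-n_0}\quad(n\ge1),\qquad
\Lambda_n(R(\la))\ge|\la-\la_0|^{-n_0}\quad(n\ge n_0).
\]
\end{Lemma}

\begin{proof}
Let $E$ be the Riesz projection and $A_0$ the restriction of $A$ to its range. By \eqref{A2},
\[
\Lambda_{n_0}((\la-A_0)^{-1})=|\la-\la_0|^{-n_0}\Lambda_{n_0}(\la-A_0).
\]
The upper bound follows from \eqref{A1}, since $R(\la)-(\la-A_0)^{-1}E$ is bounded near $\la_0$. The lower bound holds because $(\la-A_0)^{-1}$ is a restriction of $R(\la)$.
\end{proof}

We shall use the following consequence repeatedly. Suppose that a function is holomorphic on $\rho(A)$ and is $O(\Lambda_n(R))$ near each eigenvalue. Then its product with $b_r$, or with any holomorphic function having the zeros $\la_j$, has only removable singularities.

\begin{Lemma}\label{high}
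Let $A$ be of type $k$, let $\theta>\theta_k(A)$, and let $n\le\nu k$ with $\nu$ a positive integer. Then $|b|\,\Lambda_n(R)\le Ce^{\nu\theta|\xi|}$ for $\xi<0$.
\end{Lemma}

\begin{proof}
Let $V:\C^n\to H$ and $P:H\to\C^n$ be contractions. The function $f=b\det(I+PRV)$ is holomorphic on $\xi<0$. Since $\Lambda_n\le\Lambda_k^\nu$, we have $|e^{\nu\theta\la}b^{\nu-1}f|\le C$, uniformly in $P$ and $V$. Dividing a bounded holomorphic function by a Blaschke product formed with some of its zeros preserves the bound. Hence $|e^{\nu\theta\la}f|\le C$, and we conclude by \eqref{A3}.
\end{proof}

\subsection{Proof of Theorem~\ref{nec}, {\it i.e., finitely many inputs force finite type}}

Let the system be null controllable in time $T$.

\smallskip\noindent\emph{Step 1: a B\'ezout identity.}
In this step $U$ is arbitrary. The null control $u$ of minimal norm depends linearly and boundedly on $y_0$, by the closed graph theorem. By Hypothesis~\ref{hyp}, so does the trajectory $y\in L^2(0,T;H)$. Extend both by zero, and call their Laplace transforms $W(\la)y_0$ and $X(\la)y_0$ respectively. Then $X$ and $W$ are entire operator functions, and
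\begin{equation}\label{bez}
(\la-\A)X(\la)-BW(\la)=I,\qquad \|X(\la)\|+\|W(\la)\|\le Ce^{T\xi_-}.
\end{equation}
Taking adjoints gives $p=X^*(\bar\la-A^*)p-W^*B^*p$. Thus $\tau\le T_*$ for every system.

\smallskip\noindent\emph{Step 2: the spectrum is discrete.}
Now let $U=\C^m$. For $\mu\in\rho(A)$ define the entire functions
\[
D_\mu(\la)=I+(\mu-\la)W(\la)G(\mu),\qquad N_\mu(\la)=G(\mu)+(\mu-\la)X(\la)G(\mu).
\]
The first takes values in the $m\times m$ matrices, and $D_\mu(\mu)=I$. From \eqref{bez} and $(\la-\A)G(\mu)=B+(\la-\mu)G(\mu)$ we get
\begin{equation}\label{ND}
(\la-\A)N_\mu(\la)=BD_\mu(\la).
\end{equation}
Outside the discrete set of zeros of $\det D_0$, the operator $X-N_0D_0^{-1}W$ is therefore a right inverse of $\la-A$. It equals $R(\la)$ near $0$, so by analytic continuation it is a left inverse too. Its residues have finite rank. Hence $A$ has discrete spectrum.

\smallskip\noindent\emph{Step 3: the basic inequality.}
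On $\rho(A)$ we have $R=X-GW$, and $G$ has rank at most $m$. By \eqref{A1},
\begin{equation}\label{RG}
\Lambda_n(R(\la))\le C_ne^{nT\xi_-}\Lambda_m(G(\la)),\qquad n\ge1 .
\end{equation}
Let $\la,\mu\in\rho(A)$. By polar decomposition there is a contraction $P:H\to\C^m$ with $\det(I+PG(\la))=\Lambda_m(G(\la))$. By \eqref{ND},
\[
(I+PG(\la))D_\mu(\la)=I+\big[P+(\mu-\la)(W(\la)+PX(\la))\big]G(\mu).
\]
Taking determinants and using \eqref{A1} and \eqref{A2}, we obtain
\begin{equation}\label{key}
|\det D_\mu(\la)|\,\Lambda_m(G(\la))\le C(1+|\la-\mu|)^me^{mT\xi_-}\Lambda_m(G(\mu)).
\end{equation}
By \eqref{RG} and Lemma~\ref{pole}, it follows that $\det D_\mu$ vanishes at each eigenvalue at least to the order of its algebraic multiplicity.

Let $r\ge0$ and $h=r-\re\mu>0$. On the half plane $\xi<r$, the right side of \eqref{key} is at most the modulus of the zero-free function
\[
F_\mu(\la)=C_0\,\Lambda_m(G(\mu))\,(2r+1-\bar\mu-\la)^me^{mT(r-\la)},
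\]
where $C_0$ does not depend on $r$ or $\mu$. So $\det D_\mu/F_\mu$ is bounded by $1$ and is not identically zero. The eigenvalues therefore satisfy the Blaschke condition. The function $f_\mu=\det D_\mu/(b_rF_\mu)$ is holomorphic on $\xi<r$, and
\begin{equation}\label{fmu}
|f_\mu|\le1,\qquad |f_\mu|\,|b_r|\,\Lambda_m(G)\le1 .
\end{equation}
Its value at $\mu$ is given by
\begin{equation}\label{fmumu}
|f_\mu(\mu)|^{-1}=C_0\,|b_r(\mu)|\,\Lambda_m(G(\mu))\,(1+2h)^me^{mTh}.
\end{equation}
If $\re\mu\ge0$, then Lemma~\ref{lemG} turns this into
\begin{equation}\label{gam}
-\log|f_\mu(\mu)|-\log|b_r(\mu)|\le\gamma(h):=mTh+m\log(1+2h)+C .
\end{equation}
Both terms on the left are nonnegative, and $\gamma(h)/h\to mT$ as $h\to\infty$.

\smallskip\noindent\emph{Step 4: the density.}
Let $0<h<r$ and $\re\mu=r-h$. For $r-h\le s\le r$, a comparison of the individual terms gives
\[
\Pi(2s-\bar\mu)\ge\frac{r-h}{r+h}\,\Pi(r+h+i\im\mu).
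\]
Hence \eqref{bl1} and \eqref{gam} imply
\[
\frac{r-h}{r+h}\,d(r+h)\le\frac{\gamma(h)}h .
\]
Letting $r\to\infty$ and then $h\to\infty$, we get $d(A)\le mT$.

\smallskip\noindent\emph{Step 5: the two sides of \eqref{ft}.}
Use \eqref{fmumu} with $r=0$, the bound $|f_\mu(\mu)|\le1$, and \eqref{GR}. After renaming $\mu$ as $\la$, this gives
\[
|b(\la)|\,\Lambda_m(R(\la))\ge c(1+|\xi|)^{-2m}e^{-mT|\xi|},\qquad \xi<0 .
\]

For the upper bound, fix $\la\in\rho(A)$ with $\xi<0$ and choose $P$ for this point as in Step~3. Let $r>0$ and $\mu=i\eta$. The function $v=\log|b_r\det(I+PG)|$ is subharmonic. By \eqref{fmu}, it is dominated by the nonnegative superharmonic function $-\log|f_\mu|$. Consider the circle with centre $\la$ and radius $\varrho$, where $|\xi|<\varrho<r+|\xi|$. Its normalized Poisson kernel at $\mu$ is at least $(\varrho-|\xi|)/(\varrho+|\xi|)$. Therefore
\[
v(\la)\le-\frac1{2\pi}\int_0^{2\pi}\log|f_\mu(\la+\varrho e^{it})|\,dt
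\le-\frac{\varrho+|\xi|}{\varrho-|\xi|}\log|f_\mu(\mu)| .
\]
Letting $\varrho\to r+|\xi|$ and using \eqref{gam}, we find
\[
\log\big(|b_r(\la)|\,\Lambda_m(G(\la))\big)\le\gamma(r)+2|\xi|\,\frac{\gamma(r)}r .
\]
By \eqref{bl2} and \eqref{RG}, it follows that
\[
\log\big(|b|\,\Lambda_m(R)\big)\le C_r+\Big(mT+\frac{2\gamma(r)}r\Big)|\xi| .
\]
Since $r$ is arbitrary, $A$ is of type $m$ and $\theta_m(A)\le3mT$. \qed

\subsection{Proof of Theorem~\ref{suf}, {\it i.e., finite type and the Hautus test imply null controllability}}

The inequality $\tau\le T_*$ was proved in Step~1 above. Assume that $\tau<\infty$ and put
\[
d=d(A),\qquad\theta=\theta_k(A),\qquad\beta=\theta+k\tau .
\]
Fix $0<\eps<1$. After a further shift of $A$ we may assume that $d(0)\le d+\eps$. For nonnegative functions of $\la$, we write $f\preceq g$ if $f\le Ce^{c\eps|\xi|}g$, where $C$ may depend on $\eps$ but $c$ does not.

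Let $\chi$ be an entire function whose zeros, with multiplicities, are the $\la_j$. Put
\[
w(\la)=\begin{cases}|b(\la)|,&\xi\le0,\\ e^{d(0)\xi},&\xi\ge0,\end{cases}
\qquad\qquad\psi_0=\log\frac w{|\chi|}.
\]
The function $\psi_0$ is continuous on $\C$ and harmonic off the imaginary axis. The product $b$ is holomorphic across this axis, and $\partial_\xi\log|b|=\Pi$ there. So $\partial_\xi\psi_0$ has the jump $d(0)-\Pi(i\eta)\ge0$, and $\psi_0$ is subharmonic on $\C$.

\smallskip\noindent\emph{Step 1: feedbacks of rank at most $k$.}
To a pair of contractions $P:H\to\C^k$ and $V:\C^k\to U$ we associate the following functions on $\rho(A)$:
\[
q=\det(I+PGV),\qquad Z=qR-GV\adj(I+PGV)\,PR .
\]
Here $\adj$ denotes the adjugate matrix. We have $PZ=\adj(I+PGV)PR$, and hence
\begin{equation}\label{loop}
(\la-\A)Z+BVPZ=qI .
\end{equation}
Thus $Z/q$ is the closed loop resolvent for the feedback $u=-VPy$. For unit vectors $y,p\in H$,
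\[
\langle Zy,p\rangle=\det\begin{pmatrix}I+PGV&PRy\\ \langle GV\,\cdot\,,p\rangle&\langle Ry,p\rangle\end{pmatrix}.
\]
By \eqref{GR}, this matrix has the form $S_0+S_1RS_2$ with $\|S_0\|+\|S_1\|\|S_2\|\le C(1+|\xi|)$. It follows from \eqref{A1} and \eqref{A2} that
\[
\|Z\|\le C(1+|\xi|)^{k+1}\Lambda_{k+1}(R),\qquad\text{and likewise}\qquad |q|\le C(1+|\xi|)^k\Lambda_k(R).
\]
So $\chi q$ and $\chi Z$ are entire. By Lemma~\ref{high}, uniformly in $(P,V)$,
\begin{equation}\label{up}
w|q|\preceq e^{\theta\xi_-+d\xi_+},\qquad w\|Z\|\preceq e^{2\theta\xi_-+d\xi_+}.
\end{equation}

The choice $p=R^*y$ in \eqref{hautus} gives $|R^*y|\preceq e^{\tau|\xi|}(|y|+|G^*y|)$. By the min-max principle, $\Lambda_k(R)\preceq e^{k\tau|\xi|}\Lambda_k(G)$. With \eqref{ft} and \eqref{A3} this yields
\begin{equation}\label{low}
e^{-\beta|\xi|}\preceq|b|\,\Lambda_k(G)=\sup_{(P,V)}|bq|,\qquad \xi<0 .
\end{equation}

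\smallskip\noindent\emph{Step 2: selection of a sequence of feedbacks.}
We claim that there are pairs $(P_n,V_n)$, with associated functions $q_n$ and $Z_n$, and entire functions $\varphi_n$, such that
\begin{equation}\label{sel}
\sum_n|\varphi_n|^2\preceq1,\qquad
e^{-\beta\xi_-}\preceq K:=w\Big(\sum_n|\varphi_nq_n|^2\Big)^{1/2}.
\end{equation}

Fix $z\in\Z+i\Z$ with $\re z=-r\le-3$. On $|\la-z|\le2$, all the functions $bq$ are holomorphic and bounded by $e^{Cr}$. On $|\la-z|\le1$, they therefore differ from their Taylor polynomials of degree less than $N$ by at most $2^{1-N}e^{Cr}$. These polynomials form a bounded set, which spans a space of dimension $N'\le N$. Choose $N'$ of them whose determinant, in a fixed basis of this space, has modulus at least half of the supremum over all choices. By Cramer's rule, each of the polynomials is a combination of the chosen ones with coefficients of modulus at most $2$. If $q_{z,1},\dots,q_{z,N'}$ are the chosen functions, then for every pair $(P,V)$,
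\[
|bq|\le2\sum_{l\le N'}|bq_{z,l}|+(2N+1)2^{1-N}e^{Cr}\qquad\text{on }|\la-z|\le1 .
\]
Take $N=C'r$, with a large integer $C'$ independent of $z$. The last term is then absorbed by \eqref{low}, and we obtain
\[
e^{-\beta|\xi|}\preceq\Big(\sum_{l\le N'}|bq_{z,l}|^2\Big)^{1/2}\qquad\text{on }|\la-z|\le1 ,
\]
with constants independent of $z$.

To each of the pairs chosen at $z$ we attach the multiplier
\[
\varphi_z(\la)=e^{-2\eps r}\,\frac{\sinh\eps(\la-z)}{\eps(\la-z)} .
\]
It satisfies $|\varphi_z|\ge e^{-2\eps r}/2$ on $|\la-z|\le1$, and
\[
|\varphi_z(\la)|\le\frac{Ce^{\eps|\xi|-\eps r}}{1+|\eta-\im z|}\qquad\text{on }\C .
\]
Finally, we add the pair $(0,0)$, for which $q=1$, with the multiplier $1$. There are at most $C'r$ pairs for each $z$, so the first part of \eqref{sel} holds. The second part holds because the unit discs cover $\xi\le-3$, while $w$ is bounded below on $\xi\ge-3$.

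\smallskip\noindent\emph{Step 3: division.}
Let $y_1\in H$, let $f(t)=\eps^{-1}\mathbf 1_{[0,\eps]}(t)e^{At}y_1$, and let $Y$ be the Laplace transform of $f$. By Plancherel's theorem,
\[
\int|Y(\xi+i\eta)|^2\,d\eta\le Ce^{2\eps|\xi|}.
\]
We apply Theorem~\ref{skoda} with $\alpha=1+\eps$ and
\[
g_n=\chi\varphi_nq_n,\qquad \psi=(2\alpha+2)(\psi_0+\beta\xi_-)+c_1\eps|\xi| .
\]
The weight $\psi$ is continuous and subharmonic, and $|g|=Ke^{-\psi_0}$. By \eqref{sel}, if $c_1$ is large enough, independently of $\eps$, then
\[
|g|^{-2\alpha-2}e^{-\psi}=(Ke^{\beta\xi_-})^{-2\alpha-2}e^{-c_1\eps|\xi|}\le Ce^{-3\eps|\xi|}.
\]
Hence there are entire $H$-valued functions $h_n$ such that $\sum g_nh_n=Y$ and
\begin{equation}\label{hint}
\iint|h|^2e^{-2\psi_0}K^{-2\alpha}e^{-(2\alpha+2)\beta\xi_--c_1\eps|\xi|}\,d\xi\,d\eta<\infty,
\end{equation}
where $|h|^2=\sum|h_n|^2$. Define
\[
X=\sum_n\varphi_n\,\chi Z_nh_n,\qquad W=-\sum_n\varphi_n\,V_nP_n\,\chi Z_nh_n .
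\]
By the Cauchy--Schwarz inequality, \eqref{up} and \eqref{sel}, these series converge absolutely and
\[
|X|+|W|\preceq|h|\,e^{-\psi_0}e^{2\theta\xi_-+d\xi_+}.
\]
The same bound holds for the partial sums, and $|h|$ is locally bounded by the submean value inequality. So $X$ and $W$ are entire. By \eqref{loop},
\begin{equation}\label{XW}
(\la-\A)X-BW=Y .
\end{equation}
We also have $K\preceq e^{\theta\xi_-+d\xi_+}$. Thus \eqref{hint} gives
\[
\iint\big(|X|^2+|W|^2\big)e^{-2t_0\xi_+-2t_1\xi_-}\,d\xi\,d\eta<\infty,
\]
where
\[
t_0=2d+c_2\eps,\qquad t_1=3\theta+2\beta+c_2\eps,
\]
and $c_2\ge1$ depends neither on $\eps$ nor on $y_1$.

\smallskip\noindent\emph{Step 4: the control.}
By the submean value inequality, $X$ and $W$ are $O(e^{t_0\xi_++t_1\xi_-})$ and are square integrable on the imaginary axis. By the Paley--Wiener theorem, they are the two-sided Laplace transforms of square integrable functions $y$ and $u$ supported in $[-t_0,t_1]$. For $\xi>0$, equation \eqref{XW} reads $X=GW+RY$. Hence
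\[
y(t)=\int_{-t_0}^te^{\A(t-s)}\big(Bu(s)+f(s)\big)\,ds\qquad\text{for a.e. }t>-t_0 .
\]
The right side is continuous in $(\dom A^*)'$, so it vanishes at $t=t_1$. This means that
\[
e^{At_1}y_1+\int_{-t_0}^{t_1}e^{\A(t_1-s)}Bu(s)\,ds=0 .
\]
Given $y_0\in H$, take $y_1=e^{At_0}y_0$. Then $u(\cdot-t_0)$ steers $y_0$ to $0$ in time
\[
t_0+t_1=2d+5\theta+2k\tau+2c_2\eps .
\]
Letting $\eps\to0$ completes the proof. \qed

\subsection{Proof of Theorem~\ref{exi}, {\it i.e., finite type makes finitely many inputs sufficient}}

By Theorem~\ref{suf}, it is enough to construct a control operator with $\tau<\infty$.

\smallskip\noindent\emph{Step 1: division of the spectrum into finite blocks.}
Consider the points $z=r(-1+il/4)$, with $r=2,4,8,\dots$ and $l\in\Z$. We claim that each of them is the centre of a circle of radius $\varrho\in[r/2,2r/3]$ on which $\|R\|\le e^{Cr}$.

Since $\Pi(-\bar z)\le d(0)$, there are at most $Cr$ eigenvalues with $|\la_j-z|<r$. On the circle, each of them contributes to the sum in \eqref{bl3} at most
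\[
\log\frac{4r}{\big|\varrho-|\la_j-z|\big|},
\]
and the mean of this quantity over $\varrho$ is bounded. The other eigenvalues satisfy $|\la-\la_j|\ge|\bar z+\la_j|/9$, so together they contribute at most $Cr\,\Pi(-\bar z)$. For a suitable $\varrho$ we thus have $|b|\ge e^{-Cr}$ on the circle, and the claim follows from \eqref{ft}.

Enumerate the resulting open discs as $\Delta_1,\Delta_2,\dots$, with centres $z_n$ and $r_n=|\re z_n|$. They cover $\xi\le-2$. Each meets a bounded number of the others, and these have comparable radii. The sets $\Omega_n=\Delta_n\setminus\bigcup_{l<n}\overline{\Delta_l}$ are disjoint. The boundary of $\Omega_n$ consists of finitely many arcs, of total length at most $Cr_n$, on which $\|R\|\le e^{Cr_n}$.

Let $E_n$ be the Riesz projection for the eigenvalues in $\Omega_n$, let $H_n$ be its range, and let $A_n=A|_{H_n}$. Then $\dim H_n\le Cr_n$ and $\|E_n\|\le e^{Cr_n}$. The maximum principle gives
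\begin{equation}\label{comp}
\|(I-E_n)R(\la)\|\le e^{Cr_n},\qquad\la\in\Omega_n\cap\rho(A).
\end{equation}

\smallskip\noindent\emph{Step 2: inputs for one block.}
We have $1+a_{k+1}(R)=\Lambda_{k+1}(R)/\Lambda_k(R)$. By \eqref{ft} and Lemma~\ref{high}, it follows that $a_{k+1}(R)\le M:=e^{Cr_n}$ on $\Delta_n\cap\rho(A)$. So for each such $\la$ there is a subspace $F_\la\subset H_n$ of dimension at most $k$ with
\[
\operatorname{dist}(p,F_\la)\le M|(\la-A_n)^*p|,\qquad p\in H_n .
\]

Let $B_n:\C^{k+1}\to H_n$ be a matrix with independent standard complex Gaussian entries. After increasing $C$, we have $\|B_n\|\le M$ with probability at least $3/4$. For fixed $\la$ and $0<t<1$, the inequality $|B_n^*p|\ge t|p|$ holds on $F_\la$ outside an event of probability at most $Ct^4$. Indeed, if it fails, one column of the Gaussian matrix $B_n^*|_{F_\la}$ lies within $\sqrt k\,t$ of the span of the others, which has complex codimension at least $2$. When both bounds hold,
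\begin{equation}\label{block}
|p|\le2M^2t^{-1}\big(|(\la-A_n)^*p|+|B_n^*p|\big),\qquad p\in H_n .
\end{equation}
With twice the constant, \eqref{block} remains true within distance $t/(4M^2)$ of $\la$. We can cover $\Delta_n$ by $Cr_n^2M^4t^{-2}$ such neighbourhoods. For $t=c/(r_nM^2)$ with $c$ small, the total probability of failure is less than $1$. So we can fix $B_n$ with $\|B_n\|\le M$ such that \eqref{block} holds on all of $\Delta_n$, with a constant $e^{Cr_n}$.

\smallskip\noindent\emph{Step 3: summation of the blocks.}
Regard $B_n$ as a map into $H$. Let $\re\mu\ge0$ and let $s$ belong to the interval $J_n=[\im z_n-1,\im z_n+1]$. Then
\[
R(\mu)B_n=R(is)\,\frac1{2\pi i}\int_{\partial\Omega_n}\frac{is-\la}{\mu-\la}\,R(\la)B_n\,d\la .
\]
On $\partial\Omega_n$ we have $|is-\la|\le Cr_n$ and $1+|s-\im\mu|\le C|\mu-\la|$. Put $\delta_n=e^{-C'r_n}$ with $C'$ large. Taking adjoints and averaging over $s$, we get for $y\in H$
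\[
\sum_n\delta_n|B_n^*R(\mu)^*y|\le\sum_ne^{-r_n}\int_{J_n}\frac{|R(is)^*y|}{1+|s-\im\mu|}\,ds\le C|y| .
\]
The last inequality uses the boundedness of $\sum e^{-r_n}\mathbf 1_{J_n}$, the Cauchy--Schwarz inequality and Plancherel's theorem. Thus $B=\sum\delta_nB_n$ converges weakly in $\mathcal L(\C^{k+1},(\dom A^*)')$, and it is a control operator by Lemma~\ref{lemG}. Moreover, $E_nG=\delta_nRB_n$.

Let $\la\in\Omega_n\cap\rho(A)$ and $f\in H$. By duality from \eqref{block}, there are $x_n\in H_n$ and $v\in\C^{k+1}$ with
\[
(\la-A_n)x_n-\delta_nB_nv=E_nf,\qquad |x_n|+|v|\le e^{Cr_n}|f| .
\]
The vector $x=Rf+Gv$ solves $(\la-\A)x-Bv=f$, and $E_nx=x_n$. By \eqref{comp} and \eqref{GR}, also $|(I-E_n)x|\le e^{Cr_n}|f|$. Taking $f=p\in\dom A^*$ and pairing with $p$, we obtain the inequality in \eqref{hautus} at $\la$, because $r_n\le3|\xi|$. It extends to $\xi\le-2$ by continuity, and it holds on $\xi\ge-2$ because $R$ is bounded there. \qed

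\section{Examples and applications}

Both examples of \cite{PPZ}, coupled parabolic equations and delay equations, can be treated in much greater generality. We also show that finite type is stable under interconnection.

\subsection{Coupled parabolic equations with measurable coefficients}\label{secpar}

On $(0,\pi)$ consider the differential expression
\[
\ell y=(Q_2(x)y')'+Q_1(x)y'+Q_0(x)y .
\]
The $Q_i$ are bounded measurable complex $n\times n$ matrices, and $\re\langle Q_2(x)v,v\rangle\ge c|v|^2$. The matrix $Q_2$ need not be symmetric or diagonalizable. Let $A$ be the Dirichlet realization of $\ell$ in $H=L^2(0,\pi)^n$, defined by its sectorial form. It generates a compact holomorphic semigroup.

Let $\Phi(\la)v+\Psi(\la)f$ be the solution of the Cauchy problem
\[
\la y-\ell y=f,\qquad y(\pi)=0,\qquad (Q_2y')(\pi)=v ,
\]
and write its value at $x=0$ as $M(\la)v+\Gamma(\la)f$. Thus $M$ is an entire $n\times n$ matrix function, obtained by solving an ordinary differential equation.

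\begin{Proposition}\label{par}
The operator $A$ is of type $n$, and $d(A)=\theta_n(A)=0$. Consequently $\tau\le T_*\le2n\tau$ for every control operator.
\end{Proposition}

\begin{proof}
After a shift, $\omega=0$, the form of $-A$ is coercive, and the numerical range of $A$ lies in $\{\xi\le-1,\ |\eta|\le c_0|\xi|\}$. Outside the sector $\Sigma=\{\xi<0,\ |\eta|\le2c_0|\xi|\}$, the resolvent is bounded and
\begin{equation}\label{sect}
|\la-\la_j|\ge c(|\la|+|\la_j|).
\end{equation}

Call a function \emph{moderate} if its norm is at most $Ce^{C|\la|^{1/2}}$. Gronwall's lemma, applied to $(1+|\la|)|y|^2+|Q_2y'|^2$, shows that $\Phi$, $\Psi$, $M$ and $\Gamma$ are moderate.

The operator $\Phi$ has a moderate left inverse. Indeed, if $y=\Phi v$, Caccioppoli's inequality gives an interior point at which $|y|^2+|Q_2y'|^2\le C(1+|\la|)\|y\|_{L^2}^2$, and Gronwall's lemma then bounds $v$.

The operator $\Gamma$ has a moderate right inverse. To see this, define $y$ by $y(\pi)=0$ and $Q_2y'=(\pi-x)e$, where $e\in\C^n$, and put $f=\la y-\ell y$. Then $|f|\le C(1+|\la|)|e|$ and
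\[
\Gamma f=y(0)=-\Big(\int_0^\pi(\pi-x)Q_2(x)^{-1}dx\Big)e .
\]
The matrix in parentheses is invertible because its real part is positive definite.

Now $R=\Psi-\Phi M^{-1}\Gamma$. Put $\chi=\det M$. Using \eqref{A1} in both directions, and then \eqref{A2}, we find for every $n'\ge n$
\begin{equation}\label{mod}
\log\big(|\chi|\,\Lambda_{n'}(R)\big)=O(1+|\la|^{1/2}).
\end{equation}
By Lemma~\ref{pole}, the zeros of $\chi$ are the $\la_j$, with their multiplicities. Since $\chi$ has order at most $1/2$, Hadamard's theorem gives $\sum1/|\la_j|<\infty$ and $|b(\la)|=|\chi(\la)/\chi(-\bar\la)|$. Applying \eqref{mod} at $\la$ and at $-\bar\la$, we obtain
\[
\log\big(|b|\,\Lambda_n(R)\big)=O(1+|\xi|^{1/2})\qquad\text{in }\Sigma .
\]
Let $\delta(r)=\sum(r+|\la_j|)^{-1}$, which tends to $0$ as $r\to\infty$. By \eqref{sect}, $d(r)\le C\delta(r)$. By \eqref{sect} and \eqref{bl3}, $-\log|b|\le C|\xi|\,\delta(|\xi|)$ in the left half plane outside $\Sigma$. Hence $d(A)=\theta_n(A)=0$.
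\end{proof}

For boundary controls the test concerns only a finite matrix. Let $B_0$ be an $n\times m$ matrix, and consider
\begin{equation}\label{bc}
y_t=\ell y,\qquad y(0,t)=B_0u(t),\qquad y(\pi,t)=0 .
\end{equation}
This is system \eqref{sys} with $G=\Phi M^{-1}B_0$ and $B=(\omega-\A)G(\omega)$.

\begin{Theorem}\label{thmbc}
System \eqref{bc} is null controllable if and only if, for some $t>0$,
\begin{equation}\label{dettest}
\inf_{\la\in\C}\ e^{t|\la|}\det\big(M(\la)M(\la)^*+B_0B_0^*\big)>0 .
\end{equation}
It is null controllable in every positive time if and only if \eqref{dettest} holds for every $t>0$. It is NCVE if and only if \eqref{dettest} holds for some $t$ and $\det M$ has no zero with positive real part.
\end{Theorem}

\begin{proof}
For the first two statements we may shift $A$ as above. Let $\xi\ge0$, $\kappa=(1+|\la|)^{1/2}$ and $\zeta(x)=(1-\kappa x)_+B_0v$. The energy estimate for $G(\la)v-\zeta\in H_0^1(0,\pi)^n$ gives
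\[
\kappa\|G(\la)v-\zeta\|_{L^2}\le C\big(\kappa\|\zeta\|_{L^2}+\|\zeta'\|_{L^2}\big)\le C\kappa^{1/2}|v| .
\]
So Hypothesis~\ref{hyp} holds, by Lemma~\ref{lemG}.

For $\la\in\rho(A)$, the equation $(\la-\A)y-Bv=f$ means that
\[
y=\Phi e+\Psi f\qquad\text{with}\qquad Me-B_0v=-\Gamma f .
\]
Let $h(\la)$ and $h_0(\la)$ be the least norms of right inverses of $[\la-\A,\,-B]$ and $[M,\,-B_0]$. The moderate one-sided inverses of $\Phi$ and $\Gamma$ show that $1+h$ and $1+h_0$ agree up to moderate factors. By duality, $h(\la)$ is comparable to the best constant in the Hautus inequality at $\la$. It is bounded outside $\Sigma$, and inside $\Sigma$ the numbers $|\la|$ and $|\xi|$ are comparable. Finally, the determinant in \eqref{dettest} lies between $h_0^{-2n}$ and a moderate multiple of $h_0^{-2}$.

These bounds extend from $\rho(A)$ to $\C$ by continuity. Hence $\tau<\infty$ if and only if \eqref{dettest} holds for some $t$, and $\tau=0$ if and only if it holds for all $t>0$. Apply Proposition~\ref{par}, and then Corollary~\ref{ncve} to the unshifted operator.
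\end{proof}

The system studied in \cite{FGT} and in \cite[Section~3]{PPZ} is the case $n=2$, $m=1$, $Q_2=I$, $Q_1=0$, with $Q_0$ constant.

\subsection{Networks}

\begin{Proposition}\label{stab}
{\rm(i)} A finite direct sum of generators of finite type is of finite type.

{\rm(ii)} Let $A_1$ and $A_2$ be generators on $H$ whose resolvents, at some point, differ by an operator of finite rank $r$. If $A_1$ is of type $k$, then $A_2$ is of type $k+r$.
\end{Proposition}

\begin{proof}
Normalize both generators as in Section~2. In this proof the indices $1,2$ refer to $A_1,A_2$.

(i) Let the types be $k_1,k_2$ and let $k=k_1+k_2$. For the direct sum we have $\Pi=\Pi_1+\Pi_2$, $|b|=|b_1b_2|$ and
\[
\Lambda_{k_1}(R_1)\Lambda_{k_2}(R_2)\le\Lambda_k(R_1\oplus R_2)\le\Lambda_k(R_1)\Lambda_k(R_2).
\]
Now use \eqref{ft} and Lemma~\ref{high}.

(ii) The rank of the difference of the resolvents does not depend on the point. For $\mu=-1+is$, $s$ real, write $R_2(\mu)-R_1(\mu)=VP$, where $P:H\to\C^r$ and $V:\C^r\to H$ are bounded uniformly in $s$. All constants below are independent of $s$. Put
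\[
S_l(\la)=I+(\mu-\la)R_l(\la)=\big(I+(\la-\mu)R_l(\mu)\big)^{-1},\qquad l=1,2,
\]
and
\[
Q=I+(\la-\mu)PS_1V,\qquad q=\det Q .
\]
The function $q$ is meromorphic and $q(\mu)=1$. At the points of $\rho(A_1)$ where $q\ne0$, the operator $S_1^{-1}+(\la-\mu)VP$ is invertible, with inverse
\[
S_2=S_1-(\la-\mu)S_1VQ^{-1}PS_1 .
\]
The principal parts of this function have finite rank, so $A_2$ has discrete spectrum. For contractions $P':H\to\C^n$ and $V':\C^n\to H$, the Schur complement formula gives
\[
q\det(I+P'S_2V')=\det\Big(I+\begin{pmatrix}P\\P'\end{pmatrix}S_1\begin{pmatrix}(\la-\mu)V&V'\end{pmatrix}\Big).
\]
Exchanging $A_1$ and $A_2$ replaces $Q$ by $Q^{-1}$. By \eqref{A1}--\eqref{A3}, we obtain
\begin{equation}\label{two}
\begin{aligned}
|q|\,\Lambda_n(S_2)&\le C_n(1+|\la-\mu|)^{n+r}\Lambda_{n+r}(S_1),\\
\Lambda_n(S_1)&\le C_n(1+|\la-\mu|)^{n+r}\,|q|\,\Lambda_{n+r}(S_2).
\end{aligned}
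\end{equation}
With $n$ large, Lemma~\ref{pole} shows that $b_1q$ is holomorphic on $\xi<0$ and that its zeros are exactly the eigenvalues of $A_2$, with multiplicities. By Lemma~\ref{high}, $|b_1q|\le|F|$ for
\[
F(\la)=C(1+is-\la)^{2r}e^{-C\la}.
\]
So the product $b_2$ exists, and $f=b_1q/(b_2F)$ is zero-free with $|f|\le1$. Moreover,
\[
|b_2(\mu)f(\mu)|=|b_1(\mu)/F(\mu)|\ge c .
\]
The resulting bound $|b_2(\mu)|\ge c$ gives $d(A_2)<\infty$, by \eqref{bl1}. The bound $|f(\mu)|\ge c$ and Harnack's inequality give $-\log|f(\xi+is)|\le C|\xi|$ for $\xi\le-1$.

On the ray $\la=\xi+is$, $\xi\le-2$, we therefore have $\log|b_1q/b_2|=O(|\xi|)$. On the same ray, $\Lambda_n(S_l)$ and $\Lambda_n(R_l)$ agree up to powers of $|\xi|$. Hence \eqref{two} gives
\[
e^{-C|\xi|}|b_1|\,\Lambda_k(R_1)\le|b_2|\,\Lambda_{k+r}(R_2)\le e^{C|\xi|}|b_1|\,\Lambda_{k+2r}(R_1).
\]
By Lemma~\ref{high}, this proves \eqref{ft} for $A_2$ on $\xi\le-2$. On $-2\le\xi<0$ both $R_2$ and $1/b_2$ are bounded.
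\end{proof}

Matrices are of finite type, by Lemma~\ref{pole}. So is a skew-adjoint operator with compact resolvent which has at most $k$ eigenvalues in each interval of length one on the imaginary axis. Indeed, after a shift by $1$, the $k$ eigenvalues nearest to $\la$ contribute $\log\Lambda_k(R(\la))+O(1)$ to the sum in \eqref{bl3}, and the others contribute $O(1)$. This covers the string, the hinged beam, the Schr\"odinger equation on an interval and periodic transport.

\begin{Corollary}
Let $A_1$ be a finite direct sum of matrices, of skew-adjoint operators as just described, and of parabolic operators as in Section~\ref{secpar}. Let $A$ be any generator on the same space which agrees with $A_1$ on a subspace of finite codimension in $\dom A_1$. Then, for every control operator, \eqref{sys} is null controllable if and only if the exponential Hautus test holds.
\end{Corollary}

\begin{proof}
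The two resolvents agree on a subspace of finite codimension. Apply Proposition~\ref{stab} and Theorem~\ref{suf}.
\end{proof}

Thus the equations may be of different kinds, and they may be coupled by any finite set of boundary or transmission conditions which produces a semigroup on the given space.

\subsection{Delay systems}

Let $\nu$ be a finite $n\times n$ matrix measure on $[-h,0]$, and consider
\[
\dot x(t)=\int_{[-h,0]}\nu(ds)\,x(t+s)+B_0u(t)
\]
in the state space $\C^n\times L^2(-h,0)^n$. The semigroup is eventually compact. For $B_0=I$ the system is null controllable: prescribe $x(t)=(1-t)_+x(0)$ for $t\ge0$, and read off $u\in L^2(0,1+h)^n$ from the equation. By Theorem~\ref{nec}, the generator is of type $n$.

For every $B_0$, null controllability is therefore equivalent to the exponential Hautus test. NCVE holds if and only if, in addition, the function $\det\big(\la-\int e^{\la s}\nu(ds)\big)$ has no zero with positive real part. For the point delays considered in \cite{PPZ}, null controllability was characterized in \cite{OP}. Here distributed delays are allowed, and no asymptotics of the characteristic roots are needed.

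\appendix
\section{Singular values and the division theorem}

\subsection{Singular values}
We use the standard properties of singular values of bounded operators \cite[Chapter~II]{GK}. In particular, $a_j(S^*)=a_j(S)$, and $a_j(S)$ is the infimum of the norms of the restrictions of $S$ to subspaces of codimension less than $j$. The inequality $a_j(S_0+S_1SS_2)\le\|S_0\|+\|S_1\|\|S_2\|a_j(S)$ gives
\begin{equation}\label{A1}
\Lambda_n(S_0+S_1SS_2)\le\big(1+\|S_0\|+\|S_1\|\|S_2\|\big)^n\Lambda_n(S).
\end{equation}
For an $n\times n$ matrix $Q$ we have $|\det Q|=\prod_{j\le n}a_j(Q)$. Hence
\begin{equation}\label{A2}
|\det Q|\le\Lambda_n(Q),\qquad\text{and}\qquad \Lambda_n(Q^{-1})=\frac{\Lambda_n(Q)}{|\det Q|}\quad\text{if }\det Q\ne0 .
\end{equation}
Finally,
\begin{equation}\label{A3}
\Lambda_n(S)=\sup|\det(I+PSV)|,
\end{equation}
where $V$ runs over the contractions from $\C^n$ and $P$ over the contractions into $\C^n$. One inequality follows from $a_j(I+PSV)\le1+a_j(S)$. For the other, the spectral theorem provides $V$ for which $a_1(SV),\dots,a_n(SV)$ are arbitrarily close to $a_1(S),\dots,a_n(S)$. The polar decomposition then provides $P$ with $PSV=((SV)^*SV)^{1/2}$.

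\subsection{Skoda's theorem}
We need the following case of \cite[Th\'eor\`eme~1]{Sk}.

\begin{Theorem}\label{skoda}
Let $\alpha>1$ and let $\psi$ be continuous and subharmonic on $\C$. Let $g_1,g_2,\dots$ be entire functions such that $|g|^2=\sum|g_n|^2$ is locally bounded and nowhere zero. Let $Y$ be an entire function with values in a separable Hilbert space, and suppose that
\[
J=\iint|Y|^2|g|^{-2\alpha-2}e^{-\psi}\,d\xi\,d\eta<\infty .
\]
Then there are entire functions $h_n$, with values in the same space, such that
\[
Y=\sum_ng_nh_n,\qquad \iint\sum_n|h_n|^2\,|g|^{-2\alpha}e^{-\psi}\,d\xi\,d\eta\le\frac\alpha{\alpha-1}\,J .
\]
\end{Theorem}

Skoda's estimate for scalar $Y$ holds on every open subset of $\C$, with a constant independent of the number of functions. The statement for a sequence follows from the finite case by truncating the sequence on larger and larger discs and taking a weak limit. For vector-valued $Y$, apply the scalar statement to each coordinate in an orthonormal basis and add the estimates.

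\end{document}
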